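# The optimal flow of an analytic control-affine system: non coercive Mean Field Games and Monge's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal control problems with quadratic cost for real-analytic control-affine systems. The terminal cost is any lower semicontinuous function bounded below, and nothing is assumed about abnormal trajectories. We prove that almost every starting point of finite cost has exactly one optimal trajectory, and that this trajectory is a normal extremal. Before the final time, the resulting flow preserves absolute continuity of measures. Hence equilibria of the associated Mean Field Games with terminal coupling are pure and have a density. On every complete analytic sub-Riemannian manifold, in particular on every Carnot group, we deduce that Wasserstein geodesics issuing from an absolutely continuous measure stay absolutely continuous, and that Monge's problem for the distance cost has a solution.

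## 1. Introduction

This paper concerns first order Mean Field Games (briefly, MFG) in which each agent follows the dynamics
$$\dot\gamma=X_0(\gamma)+\sum_{i=1}^q\alpha_iX_i(\gamma)\tag{1.1}$$
on an $n$-dimensional manifold $M$ and minimizes
$$\int_0^T\Big(\tfrac12|\alpha|^2+F(t,\gamma)\Big)dt+g(\gamma(T)).\tag{1.2}$$
When $g$ depends on the final distribution of the population, the MFG system reads
$$\begin{cases}-\partial_tu+H(t,x,Du)=0,\\ \partial_tm-\operatorname{div}(m\,\partial_pH(t,x,Du))=0,\\ m(0)=m_0,\quad u(\cdot,T)=g[m(T)],\end{cases}\tag{1.3}$$
where $H=\frac12\sum_i(p\cdot X_i)^2-p\cdot X_0-F$ is not coercive. This setting includes the Heisenberg and Grushin dynamics, all Carnot groups, and control of the acceleration [1].

Mannucci, Marchi and Tchou [22] constructed equilibria for Heisenberg dynamics as measures on arcs, in the sense of [10]. They asked when the optimal trajectory is unique for almost every starting point. Uniqueness turns a measure on arcs into a flow, and one then wants this flow to preserve absolute continuity.

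For smooth $g$, these questions can be approached through semiconcavity [11]. For hard targets, or for the Kantorovich potentials of planning problems, three obstacles appear:

1. Optimal trajectories may be abnormal, and they may branch even in the analytic case [28].
2. The value function need not be Lipschitz. If $X_0\neq0$, it need not be continuous.
3. The measure contraction property fails already in the Engel group [9].

For a point target, the value function is known to be smooth on a nowhere trivial open set: it is dense in the sub-Riemannian case [2, 27], and see [6] for systems with drift. Whether this set has full measure is, for $X_0=0$, the minimizing Sard problem. Positive answers are given in [26] under a bound on the Goh rank and in [20] for a class of metabelian groups. Without minimality the Sard property can fail [21].

The transport theory of [3, 5, 15, 16] requires a special structure or restrictions on abnormal minimizers. For the distance cost, Monge's problem was solved in the Heisenberg group [14] and under non-degeneracy assumptions such as measure contraction [7].

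Our first aim is to prove that, for analytic $X_i$ and $F$ and arbitrary $g$, the optimal trajectories form a nonsingular flow of normal extremals. Our second aim is to deduce the consequences for (1.3) and for mass transportation. Analyticity of $F$ is used in the proof, so general running couplings are not covered. We obtain no upper bound on the density.

The main step is an Alexandrov-type theorem. At almost every point, the value function lies above a paraboloid for an anisotropic distance determined by the optimal trajectory itself. We prove this by induction on the homogeneous dimension of that distance. In each step, the trace of the second variation is a quasilinear subelliptic operator. Its mean is conserved across scales up to quadratic errors, which we sum by a Carleson estimate.

We borrow several ideas: the choice of an almost extremal point from Preiss [25], linearization around flat solutions from Savin [29], the stopping-time construction from David and Semmes [13], and the use of Bautin ideals from Françoise and Yomdin [17].

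Section 2 states the results. Section 3 studies the flow at points having a lower paraboloid. Sections 4–6 prove that such points cannot be rare, and Section 7 completes the proofs.

## 2. Preliminaries: definitions, assumptions and main results

### 2.1 Notations

The manifold $M$ is connected and real analytic. Null sets are those of Lebesgue measure in charts. We write $u(x,t)$ for the value function of (1.1)–(1.2). A *normal extremal* is a solution of $\dot x=-\partial_pH$, $\dot p=\partial_xH$, and its control is $\alpha_i=-p\cdot X_i$.

### 2.2 Assumptions and main results

- **(H1)** The fields $X_0,\dots,X_q$ are analytic. The Lie algebra generated by the fields $\operatorname{ad}_{X_0}^kX_i$ ($k\ge0$, $i\ge1$) has rank $n$ at some point.
- **(H2)** $F$ is analytic near $[0,T]\times M$ and bounded below. The cost $g:M\to(-\infty,+\infty]$ is lower semicontinuous and bounded below.
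- **(H3)** Trajectories starting in a compact set, with controls bounded in $L^2$, exist on $[0,T]$ and stay in a compact set.

Assumption (H3) holds for fields of at most linear growth on $\mathbb R^n$ and for complete sub-Riemannian structures. By the direct method, $u$ is lower semicontinuous and optimal controls exist wherever $u$ is finite.

**Theorem 2.1.** *Assume (H1)–(H3). There is a $\sigma$-compact set $\mathcal G$ of full measure in $\{u(\cdot,0)<\infty\}$ with the following properties.*

1. *Every $x\in\mathcal G$ has exactly one optimal control. Its trajectory $\gamma_x$ is the projection of a normal extremal.*
2. *For every $t<T$, the map $x\mapsto\gamma_x(t)$ is injective on $\mathcal G$, and the preimage of every null set is null.*

An *equilibrium* of (1.3) is a probability measure $\mathbf P$ on arcs, with time marginals $m(t)$ and $m(0)=m_0$, concentrated on optimal trajectories of finite cost for $g[m(T)]$.

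**Corollary 2.1.** *Assume (H1)–(H3) for each $g[m]$, and let $m_0$ be absolutely continuous. Then every equilibrium is the image of $m_0$ under $x\mapsto\gamma_x$, and $m(t)$ is absolutely continuous for all $t<T$.*

**Corollary 2.2.** *Assume (H1)–(H3), with $g=0$ at one point and $g=+\infty$ elsewhere. Then $u(\cdot,0)$ is analytic on an open set of full measure in its domain, and the optimal controls from this set are not singular.*

**Theorem 2.2.** *Let $X_1,\dots,X_q$ be analytic bracket-generating fields whose distance $d$ is complete. Let $m_0,m_1$ be compactly supported probability measures, with $m_0$ absolutely continuous.*

1. *The geodesic $(m_t)$ from $m_0$ to $m_1$ for the quadratic Wasserstein distance is unique, and $m_t$ is absolutely continuous for all $t<1$.*
2. *Some optimal plan for the cost $d(x,y)$ is induced by a map.*

**Remark 2.1.** A point target shows that $t=T$ must be excluded. For $X_0=0$ and $F=0$, Corollary 2.2 reduces to the minimizing Sard property.

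## 3. Formulation of the optimal control problem

### 3.1 Shifted systems and necessary conditions

A *system* $\Sigma=(Y_i,b_i)_{i\le q}$ consists of vector fields and functions which are analytic in $(t,x)$, for $t$ near $[0,1]$. It represents the dynamics $\dot x=\sum v_iY_i(t,x)$ with cost $\int(\frac12|v|^2+v\cdot b)$. We pair it with a lower semicontinuous function $u(x)$.

Besides changes of coordinates, we use three operations on $(\Sigma,u)$.

- The *gauge* by a function $\ell$ gives $(Y_i,b_i+Y_i\ell)$ and $u-\ell$.
- The *scaling* by $s>0$ gives $(sY_i,b_i/s)$ and $u/s^2$.
- The *shift* by a control $\alpha$ keeps $u$ and gives the system $\Sigma^\alpha$ with
$$Y_i^\alpha(t)=\Phi_t^*Y_i(t),\qquad b_i^\alpha=\alpha_i+b_i(t,\Phi_t)-Y_i^\alpha\Lambda.\tag{3.1}$$
Here $\Phi_t=\Phi_t^\alpha$ is the flow of $\alpha$ and $\Lambda(t,\cdot)=\int_0^t\alpha\cdot b(r,\Phi_r)\,dr$.

Under $\gamma(t)=\Phi_t(z(t))$, the control $\alpha+v$ for $\Sigma$ becomes the control $v$ for $\Sigma^\alpha$. The two costs differ by a function of the final point. Moreover $(\Sigma^\alpha)^v=\Sigma^{\alpha+v}$.

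For problem (1.1)–(1.2) we define $\Sigma^\alpha$ on $[0,T]$ by (3.1), using the flow of (1.1), $Y_i=X_i$, $b=0$ and $\Lambda=\int_0^tF(r,\Phi_r)\,dr$. Put $u^\alpha(z,t)=u(\Phi_tz,t)+\Lambda(t,z)+\frac12\int_0^t|\alpha|^2$. By dynamic programming,
$$t\mapsto u^\alpha(z(t),t)+\int_0^t\big(\tfrac12|v|^2+v\cdot b^\alpha\big)\tag{3.2}$$
is nondecreasing along trajectories and constant along optimal ones.

We call $\alpha$ the *extremal control* of $\xi\in T_x^*$ if
$$\xi\cdot Y_i^\alpha(t,x)+b_i^\alpha(t,x)=0\quad\text{for all }i,t.\tag{3.3}$$
Setting $\Phi_t^*p(t)=\xi-d\Lambda$ shows that this is the control of the normal extremal starting at $\xi$. It is unique and analytic in $(t,\xi)$.

For $\phi\in C^2$, let $\alpha$ be the extremal control of $d\phi(x)$ and define
$$D[\phi](x;v)=\tfrac12\|v\|_2^2-\iint_{t<r}\sum_{i,k}v_i(t)v_k(r)\,Y_k^\alpha(r)\big(Y_i^\alpha(t)\phi+b_i^\alpha(t)\big)(x)\,dt\,dr .$$
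This quadratic form is invariant under all our operations. So is the following property of $(\Sigma,u)$.

**(S)** If $\phi$ touches $u$ from below at $x$, and the extremal of $d\phi(x)$ exists on the whole time interval, then $D[\phi](x;\cdot)\ge0$.

**Lemma 3.1.** *The function $u(\cdot,0)$ satisfies (S) on every interval $[0,\tau]$ with $\tau\le T$.*

*Proof.* Let $\alpha$ be optimal from $x$. Consider the trajectories of $\Sigma^\alpha$ with $z(\tau)=x$. By (3.2), $v=0$ is a local minimizer of
$$\int_0^\tau\Big(\tfrac12|v|^2+v\cdot(Y^\alpha\phi+b^\alpha)(t,z(t))\Big)dt .$$
The first variation gives (3.3), and the quadratic term is $D[\phi](x;v)$. ∎

### 3.2 Good points

A *label* is an $n$-tuple $W_1,\dots,W_n$ of formal brackets of the fields $Y_i(t)$, with $t$ rational. Let $d_1\le\dots\le d_n$ be their lengths. When they form a basis at $x$ for $\Sigma^\alpha$, they define the chart
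$$\Psi_{x,\alpha}(z)=e^{z_nW_n}\circ\dots\circ e^{z_1W_1}(x).$$
We give $z_k$ degree $d_k$ and $\partial_{z_k}$ degree $-d_k$, and we put
$$\delta_sz=(s^{d_k}z_k)_k,\qquad\|z\|=\max_k|z_k|^{1/d_k},\qquad\mathbb B_\lambda=\{\|z\|<\lambda\}.$$
The coordinates of degree one are denoted by $z^{(1)}$.

The *$s$-dilate* of $(\Sigma,u)$ is its pull-back by $\delta_s$, scaled by $s$. It multiplies a term of degree $e$ in $Y$ by $s^{e+1}$, and a term of degree $e$ in $b$ by $s^{e-1}$. We call *singular* the Taylor terms of degree $\le-2$ in $Y$ and of degree $0$ in $b$.

The *type* of a system at $x$ is the least value of $\sum d_k$ over the labels which form a basis at $x$. A label realizing the type is adapted to the flag of brackets. Its chart is therefore privileged, so the fields $Y_i(t)$ have no singular terms in it [19, Section 2.1].

**Definition 3.1.** A point $x$ with $u(x)<\infty$ is *good* if there are a covector $\xi$, with extremal control $\alpha$ on some interval $[0,\tau]$, and a label forming a basis at $x$ for $\Sigma^\alpha$, such that in the chart $\Psi_{x,\alpha}$ the fields $Y_i^\alpha(t)$ have no singular terms and
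$$u(z)\ge u(0)+\xi^{(1)}\cdot z^{(1)}-C\|z\|^2\quad\text{near }z=0.\tag{3.4}$$
We denote the set of good points by $\mathcal G$.

This notion is invariant under our operations. Fix the label, $\tau$, the constant and the neighbourhood in (3.4), an upper bound for $u(x)$, and a lower bound for $|\det(W_k)|$. Confine $(x,\xi)$ to a compact set on which the extremals exist up to time $\tau$. By lower semicontinuity, the corresponding good points form a compact set, which we call a *piece*. Thus $\mathcal G$ is a countable union of pieces.

**Lemma 3.2.** *If $x$ is good for $u(\cdot,0)$, then its extremal exists on $[0,T]$, and $\alpha$ is the only optimal control from $x$.*

*Proof.* Work with $\Sigma^\alpha$ in the chart $\Psi_{x,\alpha}$, gauged by $u(x,0)+\xi^{(1)}\cdot z^{(1)}$. Let $U(z,t)$ be the transformed value function.

By analyticity in $t$, the fields have no singular terms as long as the extremal exists. Hence $|\dot z_k|\le C|v|\,\|z\|^{d_k-1}$, which gives
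$$\|z(t')\|\le C\Big(\|z(t)\|+\int_t^{t'}|v|\Big).$$
By (3.3) we have $|b|\le C\|z\|$. By (3.2) and (3.4) we have $U(z,t)\ge U(z,0)\ge-C\|z\|^2$.

Now apply (3.2) to an optimal arc that stays in the chart on $[t,t+h]$. Since $(\int|v|)^2\le h\int|v|^2$, for small $h$ we obtain
$$\int_t^{t+h}|v|^2\le4U(z(t),t)+C\|z(t)\|^2.\tag{3.5}$$

Suppose an optimal control agrees with $\alpha$ on $[0,t)$. The extremal extends past $t$, because the adjoint equation is linear. Moreover $z(t)=0$ and $U(0,t)=0$. By (3.5), the two controls agree a little longer. ∎

### 3.3 The flow on the good set

**Lemma 3.3 (Division).** *Let $c(t;a)$ be analytic near $[0,T]\times\{0\}\subset\mathbb R\times\mathbb R^N$, and let $I\subset[0,T]$ be a nontrivial interval. There are finitely many $t_l\in I$ and functions $h_l$, analytic near $[0,T]\times\{0\}$, such that*
$$c(t;a)=\sum_l c(t_l;a)\,h_l(t;a).$$

*Proof.* The ideal of germs generated by the $c(t;\cdot)$, $t\in I$, is generated by finitely many $c(t_l;\cdot)$. Membership modulo a power of the maximal ideal is an analytic condition on $t$. By Krull's theorem, $c(t;\cdot)$ therefore lies in the ideal for all complex $t$ near $[0,T]$.

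The elements of the ideal form a closed subspace of the Bergman space of a small polydisc. By the Baire and open mapping theorems, they can be divided by the $c(t_l;\cdot)$ through bounded linear operators into the Bergman space of a smaller polydisc. Apply these operators to $c(t;\cdot)$ and take real parts. ∎

Applied to the difference of two extremal controls, the lemma gives
$$\|\alpha-\tilde\alpha\|_{C^1([0,T])}\le C\|\alpha-\tilde\alpha\|_{L^\infty(I)}\le C'\|\alpha-\tilde\alpha\|_{L^2(I)}\tag{3.6}$$
locally uniformly in the initial covectors. The second inequality follows from the first by interpolation.

**Proposition 3.1.** *For $t<T$, the map $x\mapsto\gamma_x(t)$ is injective on $\mathcal G$, and preimages of null sets are null.*

*Proof.* Suppose $\gamma_x(t)=\gamma_{\tilde x}(t)$. Concatenation and Lemma 3.2 show that the controls agree on $[t,T]$. By analyticity they agree everywhere, so $x=\tilde x$.

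Let $E$ be a compact subset, of small diameter, of a piece with $\tau=T$. By uniqueness, the optimal control $\alpha_x$ is continuous on $E$. Put $\Psi_{x,t}=\Phi_t^{\alpha_x}\circ\Psi_{x,\alpha_x}$ and
$$\sigma=\sigma(x,\tilde x)=\max\big(\|\Psi_{x,0}^{-1}\tilde x\|,\ \|\alpha_{\tilde x}-\alpha_x\|_\infty\big).$$
We claim that, for some $\epsilon>0$, the sets $\Psi_{x,t}(\mathbb B_{\epsilon\sigma})$ and $\Psi_{\tilde x,t}(\mathbb B_{\epsilon\sigma})$ are disjoint whenever $x\ne\tilde x$.

Take the $\sigma$-dilates of the two systems used in Lemma 3.2, with value functions $U$ and $\tilde U$. They are uniformly bounded and close to triangular polynomial systems. In the first one, $\gamma_{\tilde x}$ is a trajectory $z(\cdot)$ with control $v$, and
$$\max(\|z(0)\|,\|v\|_\infty)=1.$$
The second system is obtained from the first by the shift $v$, a chart and a gauge. Thus
$$\tilde U(\cdot,t)=U(\Theta\,\cdot,t)+\lambda,\qquad\Theta(0)=z(t),$$
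where $\Theta$, $\Theta^{-1}$ and $\nabla\lambda$ are uniformly bounded in $C^1$ on bounded sets. For the gauge term, note that its derivatives along the fields are differences of the bounded functions $b$, and that the brackets span.

Suppose the two sets meet. Then $z(t)$ and $\Theta^{-1}(0)$ are $o(1)$ as $\epsilon\to0$. Since $U(0,t)=\tilde U(0,t)=0$,
$$U(z(t),t)=-\lambda(0)=-\tilde U(\Theta^{-1}(0),t)+o(1)\le o(1).$$
By (3.5) and (3.6), $\|v\|_\infty=o(1)$. Then $z(0)=o(1)$, a contradiction. This proves the claim.

Given $s>0$, choose successively points $x_i\in E$ with $\sigma(x_i,x_k)\ge s$ for $i<k$, as long as possible. The sets $\Psi_{x_i,t}(\mathbb B_{\epsilon s})$ are disjoint, and the sets $\Psi_{x_i,0}(\mathbb B_s)$ cover $E$. All these sets have comparable measure. Letting $s\to0$ gives
$$|\{\gamma_x(t):x\in E\}|\ge c|E|.$$
Inner regularity completes the proof. ∎

## 4. The blow-up problem

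### 4.1 Bad sequences

We say that $\Sigma_j\to\Sigma$ *tamely* if, on each bounded region, $\Sigma_j=\Sigma(a_j)$ for large $j$, where $\Sigma(a)$ is an analytic family, $\Sigma(0)=\Sigma$, and $a_j\to0$ in some $\mathbb R^N$. Shifts, charts and gauges that depend analytically on convergent parameters preserve tame convergence.

**Lemma 4.1.** *Let $\Sigma_j$ converge tamely near $0$ and let $s_j\to0$. If the singular terms of the $s_j$-dilates are uniformly bounded, then a subsequence of the dilates converges tamely on $\mathbb R^n$.*

*Proof.* The nonsingular part is analytic in $(t,z,a,s)$. Each of the finitely many singular coefficients has the form $s^{-e}c(t;a)$. By Lemma 3.3, it equals $\sum_l s^{-e}c(t_l;a)h_l(t;a)$. Take the bounded numbers $s_j^{-e}c(t_l;a_j)$ as additional parameters. ∎

**Definition 4.1.** A sequence $(\Sigma_j,u_j)$ satisfying (S) is *bad* on an open set $\Omega$ if $\Sigma_j\to\Sigma$ tamely on $\mathbb R^n$ and $|\mathcal G_j\cap K|\to0$ for every compact $K\subset\Omega$.

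Let $\underline u$ be the lower relaxed limit of $u_j$. A *contact* is a pair $(x,\phi)$ such that $\phi\in C^2$ touches $\underline u$ from below at $x\in\Omega$, and the $\Sigma$-extremal control $\alpha$ of $d\phi(x)$ exists on $[0,1]$. Its *type* is the type of $\Sigma^\alpha$ at $x$.

**Proposition 4.1.** *No bad sequence has a contact of finite type.*

The proof occupies the rest of this section and Sections 5 and 6.

**Lemma 4.2.** *Let $(x,\phi)$ be a contact, and take a label realizing its type. In the chart $\Psi_{x,\alpha}$, gauge $\Sigma^\alpha$ by the part of $\phi$ of degree $\le1$. Let $\hat\Sigma$ be the limit of its dilates as $s\to0$, and let $G$ be the part of $\phi$ of degree $2$.*

*Then there is a sequence, bad on $\mathbb R^n$, with limit $\hat\Sigma$, such that $\underline u\ge G$ and $\underline u(0)=0$. Moreover $D[G](0)=D[\phi](x)\ge0$.*

*Proof.* The transformed limit system has no singular terms, because the chart is privileged and (3.3) holds. Pass to a subsequence with $x_j\to x$ and $u_j(x_j)\to\phi(x)$.

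Apply the same fixed operations to $(\Sigma_j,u_j)$, and dilate by $s_j\to0$. If $s_j$ decreases slowly enough, then the singular terms and the measure of the good set tend to zero, and $\underline u$ is as stated. Lemma 4.1 gives tameness.

The equality of the quadratic forms follows from invariance. For positivity, apply (S) at the minimum points of $u_j-\phi+|\cdot-x|^4$ and pass to the limit. ∎

Suppose that Proposition 4.1 fails. Let $Q$ be the least type of any contact of any bad sequence. Fix a corresponding label and the system $\hat\Sigma=(\hat Y,\hat b)$ of Lemma 4.2.

The fields $\hat Y_i(t)$ are homogeneous of degree $-1$ and bracket generating. The functions $\hat b_i(t)$ are homogeneous of degree $1$. The chart of $\hat\Sigma$ at $0$ is the identity.

### 4.2 Model systems

A polynomial system is *filtered* if $\deg Y\le-1$ and $\deg b\le1$. It is a *model* if its part of top degree is $\hat\Sigma$. A polynomial map is *filtered* if its $k$-th component has degree $\le d_k$, and *unipotent* if its part of top degree is the identity. Below, $P$ denotes a polynomial of degree $\le2$ and $G$ its homogeneous part of degree $2$.

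Fix an orthonormal basis $(v_l)$ of $L^2([0,1];\mathbb R^q)$ and define
$$\mathcal T[\phi](x)=\sum_l2^{-l}D[\phi](x;v_l).$$
This is a smooth function of the 2-jet of $\phi$, invariant under our operations.

**Lemma 4.3.**

**(a)** *The flows and charts of a filtered system are filtered maps. For a model they are unipotent, and $\Sigma^\alpha$ is again a model in the chart $\Psi_{x,\alpha}$.*

**(b)** *For a filtered system, the extremal control of $dP(x)$ exists on $[0,1]$ and is affine in $x^{(1)}$. The form $D[P](x)$ does not depend on $x$. For a model it depends only on $G$; we then write $D_G$ and $\mathcal T(G)$.*

**(c)** *The sets $\{G:D_G\ge0,\ \mathcal T(G)\le C\}$ are compact.*

**(d)** *For a model, the linearization of $\mathcal T$ at $P$ is $-\mathcal L_P$, where*
$$\mathcal L_P=\sum_{l=1}^NZ_l^2+Z_0,\qquad\deg Z_l\le-1,\quad\deg Z_0\le-2 .$$
*The part of top degree of $\mathcal L_P$ depends only on $G$, and $Z_1,\dots,Z_N$ are bracket generating at every point.*

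*Proof.* (a) Integrate the triangular equations, and compare the parts of top degree.

(b) Modulo terms of degree $\le-3$,
$$Y_i^\alpha(t)=Y_i(t)+\int_0^t\sum_k\alpha_k(r)[Y_k(r),Y_i(t)]\,dr .$$
So (3.3) becomes a linear Volterra equation
$$\alpha(t)+\int_0^tk_G(t,r)\alpha(r)\,dr=-(Y(t)P+b(t))(x),\tag{4.1}$$
whose right side is affine in $x^{(1)}$. For *every* control $\alpha$, the kernel in $D[P]$ is a constant determined by the parts of top degree. For a model it equals $\hat Y_k(r)(\hat Y_i(t)G+\hat b_i(t))$.

(c) An unbounded sequence would give, after normalization, some $G\ne0$ whose kernel $-\hat Y_k(r)\hat Y_i(t)G$ defines a nonnegative form vanishing on every $v_l$. The kernel then vanishes for $t<r$, and by analyticity for all $t,r$. Using bracket generation and homogeneity twice, we get $G=0$.

(d) Since the kernel of $P$ does not depend on $\alpha$, we linearize with $\alpha=\alpha(x)$ frozen. This gives $\frac12\sum_l2^{-l}V_l^2$ plus a field of degree $\le-2$, where
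$$V_l(x)=\int_0^1v_l(t)\cdot Y^{\alpha(x)}(t,x)\,dt .$$
The $V_l$ have degree $\le-1$. They lie in a finite-dimensional space, so the sum can be rewritten with finitely many squares. Their parts of top degree span the same space as the fields $x\mapsto\hat Y_i^{\alpha(x)}(t,x)$, where now $\alpha(x)$ is the extremal control of $dG(x)$ for $\hat\Sigma$.

Let $\mathcal N$ be the Nagano leaf [23] of these fields through $0$, and put $\Xi_t(x)=\Phi_t^{\alpha(x)}(x)$. The variation formula gives
$$d\Xi_t=d\Phi_t^{\alpha(x)}\circ(I+A_t),$$
where $A_t$ has range in $T_x\mathcal N$ and is small for small $t$. Therefore the tangent space of $\Xi_t(\mathcal N)$ is $d\Phi_t^{\alpha(x)}(T_x\mathcal N)$, which contains every $\hat Y_i(t)$.

In particular $\partial_t\Xi_t$ is tangent to $\Xi_t(\mathcal N)$. By the constant rank theorem, $\Xi_t(\mathcal N)=\mathcal N$ near $0$. So all the $\hat Y_i(t)$ are tangent to $\mathcal N$, and $\dim\mathcal N=n$.

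Finally, a determinant of homogeneous brackets which is nonzero at $0$ has degree $0$. It is therefore constant, and it is unchanged by terms of lower degree. ∎

Let $\tau_*\ge0$ be the infimum of $\mathcal T(G)$ over all $G$ for which there is a sequence, bad on $\mathbb R^n$, with limit $\hat\Sigma$, $\underline u\ge G$ and $\underline u(0)=0$.

Consider a contact of a bad sequence whose limit is a model. By (a), its type is at most $Q$. By minimality it equals $Q$, so our label realizes it. Then (a) and Lemma 4.2 give
$$Y^\alpha=\hat Y\ \text{ in the chart }\Psi_{x,\alpha},\qquad\mathcal T[\phi](x)\ge\tau_*.\tag{4.2}$$

Put $\mathcal K_0=\{G:D_G\ge0,\ \mathcal T(G)\le\tau_*+1\}$, and let $\mathcal K$ be its closed 1-neighbourhood. We call $P$ *bounded* if $G\in\mathcal K$ and its part of degree one has norm at most $1$.

## 5. The linearized equation

### 5.1 Supersolutions

Consider the operators $\mathcal L_P$ for bounded $P$ and for models whose singular coefficients are bounded by $1$. Let $\mathfrak L$ be the closure of the set of their rescalings $\lambda^2\delta_\lambda^*\mathcal L_P$, $\lambda\ge1$. It is a compact family of Hörmander operators.

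**Lemma 5.1.** *There are constants $R,C$ and a modulus $\omega$ with the following property. Let $\mathcal L\in\mathfrak L$ and $|c|\le1$. Let $\psi\ge0$ be a lower semicontinuous viscosity solution of $\mathcal L\psi\le c$ in $\mathbb B_R$, with $\iota=\inf_{\overline{\mathbb B}_1}\psi\le1$. Then:*

**(a)** *$\|\psi\|_{L^1(\mathbb B_5)}\le C(\iota+|c|)$, and $\nu=c-\mathcal L\psi$ is a nonnegative measure in $\mathbb B_5$.*

**(b)** *The function $\psi^\rho(z)=\inf_{|\tilde z-z|<\rho}\psi(\tilde z)$ satisfies $\|\psi-\psi^\rho\|_{L^1(\mathbb B_3)}\le\omega(\rho)$.*

**(c)** *For each $\varepsilon>0$ there is $c_*>0$ such that, if $\nu(\mathbb B_{3/2})\le c_*$, then some smooth $h$ satisfies on $\mathbb B_{5/4}$*
$$\|h\|_{C^4}\le C,\qquad|\mathcal Lh-c|\le\varepsilon,\qquad\psi\ge h-\varepsilon,\qquad\|\psi-h\|_{L^1}\le\varepsilon .$$

*Proof.* Since $\mathcal Lz_1^2$ is a positive constant, adding a quadratic function of $z_1$ reduces us to $c=0$.

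The fields are triangular and divergence free, so $\mathcal L$ and $\mathcal L^*$ generate Markov semigroups. By Hörmander's estimates [18], the kernel $p_t(x,z)$ of $e^{t\mathcal L}$, extended by zero for $t\le0$, is smooth off $\{t=0,\ x=z\}$, locally uniformly over $\mathfrak L$. It is positive for $t>0$ by Bony's maximum principle [8]. Put
$$e(t)=\sup\{p_r(x,z):r\le t,\ \|x\|=R/2,\ z\in\mathbb B_5\}.$$
Then $e(t)\le C_Rt^2$, and scaling gives $e(1)\le CR^{-Q}$.

Let $\varphi\in C_c^\infty(\mathbb B_5)$ with $0\le\varphi\le\psi$. The parabolic maximum principle in $\mathbb B_{R/2}$ gives
$$\psi\ge e^{t\mathcal L}\varphi-e(t)\|\varphi\|_1 .$$
Take $t=1$, and fix $R$ so large that $2e(1)\le p_1$ on $\mathbb B_5\times\mathbb B_5$. This proves the $L^1$ bound. Letting $\varphi\uparrow\psi$ gives
$$\psi\ge\psi_t:=e^{t\mathcal L}(\psi1_{\mathbb B_5})-Ct^2\quad\text{in }\mathbb B_5.\tag{5.1}$$

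For a test function $\chi$ we have
$$\int\chi(\psi-\psi_t)=-t\int\psi\,\mathcal L^*\chi+O(t^2).$$
Hence $\nu\ge0$ and $\|\psi-\psi_t\|_{L^1(\mathbb B_4)}\le Ct$. Since $\psi_t$ is uniformly smooth for fixed $t$, this proves (b) and shows that our class of functions is compact in $L^1(\mathbb B_4)$.

For (c), take a sequence with $\nu(\mathbb B_{3/2})\to0$. An $L^1$ limit $h$ solves the limit equation in $\mathbb B_{3/2}$, so it is smooth with the stated bound. By (5.1), the lower relaxed limit of the sequence is at least $h$. ∎

### 5.2 Frames

Let $(\Sigma,u)$ be far along a bad sequence with limit $\hat\Sigma$. A *frame* is a triple $B=(y,p,s)$ with $0<s\le1$ and $(y,p)$ in a fixed large compact set.

Let $\alpha_B$ be the extremal control of $p\cdot dx^{(1)}$ at $y$, and put $\Psi_B=\Psi_{y,\alpha_B}\circ\delta_s$. Define $(\Sigma_B,u_B)$ by shifting by $\alpha_B$, gauging by $p\cdot x^{(1)}$, passing to the chart $\Psi_{y,\alpha_B}$, and taking the $s$-dilate.

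We write $\lambda B=\Psi_B(\mathbb B_\lambda)$, and also $B$ for the box $1B$. Its measure is comparable to $s^Q$. The frame is *admissible* if the singular coefficients of $\Sigma_B$ are bounded by $1$.

Fix $\epsilon_0>0$ so small that, for the models in the definition of $\mathfrak L$, extremals exist on $[0,1]$ for all functions which are $2\epsilon_0$-close in $C^3(\mathbb B_R)$ to a bounded $P$.

**Lemma 5.2.** *For each large integer $j$, with $\kappa=1/j$, there are a pair $(\Sigma,u)$, a polynomial $G_0\in\mathcal K_0$ and a number $\eta\in(0,1)$ with the following properties.*

**(A1)** *On $\mathbb B_j$, the system $\Sigma$ is $\kappa^3$-close to $\hat\Sigma$ in $C^j$, uniformly in $t$. There, $u\ge G_0-\kappa^2$ and $|\mathcal G\cap\mathbb B_j|\le\kappa\eta$. Moreover $u\le G_0+\kappa^2$ at some point of $\mathbb B_\kappa$, and $|\mathcal T(G_0)-\tau_*|\le\kappa^2$.*

**(A2)** *Let $B$ be admissible and* sparse, *meaning $|\mathcal G\cap RB|\le\eta s^Q/\kappa$. Let $\phi$ be $\epsilon_0$-close in $C^3(\mathbb B_R)$ to a bounded $P$. Suppose that $u_B-\phi$ attains at $z$ its finite minimum over a Euclidean ball of centre $z$ and radius $\kappa$ contained in $\mathbb B_R$. Then*
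$$\mathcal T[\phi](z)\ge\tau_*-\kappa^2 .$$
*Moreover, if $\alpha$ is the extremal control of $d\phi(z)$, the fields of $\Sigma_B^\alpha$ in the chart $\Psi_{z,\alpha}$ are $\kappa^2$-close to $\hat Y$.*

*Proof.* Choose a bad sequence as in the definition of $\tau_*$, with $\mathcal T(G_0)\le\tau_*+\kappa^2$.

Suppose (A2) fails for arbitrarily small $\eta$ and arbitrarily late members of the sequence. By Lemma 4.1, the offending pairs $(\Sigma_B,u_B)$, after subtracting constants, contain a sequence which is bad on $\mathbb B_R$ and whose limit is a model. The functions $\phi$ converge in $C^2$ to a contact violating (4.2).

So we may fix $\eta$ such that (A2) holds for all late members. We then go far enough along the sequence to obtain (A1). ∎

From now on $j\to\infty$, and all estimates hold for large $j$, uniformly in the frames. We fix, in this order, a large $R'\gg R$, a small $\theta$, and a small $\rho$. Constants are independent of $\theta$ and $\rho$ unless indicated, and $C_\rho$ may also depend on $\theta$.

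By (A1), the system of $(y,p,1)$ is $O(\kappa^3)$-close to a model. Dilation multiplies the terms of higher degree by at least one factor $s$. Therefore, for admissible $B$, on bounded sets and in every $C^N$ norm:

**(F1)** $\Sigma_B$ is $O(\kappa^3s)$-close to a filtered system, which is $O(\kappa^3)$-close to a model.

Call $\tilde B=(\tilde y,\tilde p,s)$ a *$\lambda$-neighbour* of $B$ if $\tilde y\in\lambda B$ and $|\tilde p-p|\le\lambda s$. Its chart is obtained from $\Sigma_B$ by solving differential equations with bounded data. Lemma 4.3 gives:

**(F2)** $\Psi_B^{-1}\Psi_{\tilde B}$ is $O(\kappa^3s)$-close to a filtered map which is bounded together with its inverse. The singular terms of $\Sigma_{\tilde B}$ are bounded. These bounds depend only on $\lambda$.

Applying (F2) at scale $\lambda s$ gives $\lambda\tilde B\subset C\lambda B$ and $\lambda B\subset C\lambda\tilde B$. It also follows that polynomials of degree $\le2$ remain such in the chart of a neighbour, up to $O(\kappa^3s)$.

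### 5.3 Flat frames and their children

An admissible frame is *flat* if it is equipped with a bounded polynomial $P_B$, with top part $G_B$, such that
$$|\mathcal T(G_B)-\tau_*|\le\kappa,\qquad u_B\ge P_B\ \text{ on }\mathbb B_R,\qquad u_B<P_B+\kappa\ \text{ somewhere in }\mathbb B_1 .$$
We put $\phi_B=p\cdot x^{(1)}+s^2P_B\circ\Psi_B^{-1}$.

Take any sequence of sparse flat frames, with $j\to\infty$. Along a subsequence,
$$G_B\to G,\qquad\mathcal L_{P_B}\to\mathcal L\in\mathfrak L,\qquad\frac{\mathcal T(G_B)-\tau_*}{\kappa}\to c,$$
and $(u_B-P_B)/\kappa$ $\Gamma$-converges to a function $\psi\ge0$. We call $\psi$ a *profile*.

If $\varphi$ touches $\psi$ strictly from below, apply (A2) to $P_B+\kappa\varphi$. Since
$$\mathcal T[P_B+\kappa\varphi]=\mathcal T(G_B)-\kappa\mathcal L\varphi+o(\kappa),$$
we get $\mathcal L\varphi\le c$ at the touching point. Thus Lemma 5.1 applies to every profile.

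In particular $\psi$ is finite almost everywhere in $\mathbb B_5$, so touching points are dense there. By (S), $G\in\mathcal K_0$. By (A2) and density, for every $z\in\mathbb B_4$ the extremal control $\alpha$ of $dP_B(z)$ satisfies
$$Y_B^\alpha=\hat Y+o(1)\quad\text{in the chart }\Psi_{z,\alpha}.\tag{5.2}$$

A *child* of $B$ is a flat frame $B'=(y',p',\theta s)$ with
$$y'\in\overline B,\qquad|p'-p|\le C_1s,\qquad\|(\phi_{B'}-\phi_B)\circ\Psi_B\|_{C^4(\mathbb B_6)}\le C_1\kappa s^2 .$$

**Lemma 5.3.** *There is $C_1$ such that, for every small $\theta$, there is $c_*>0$ with the following property. If a sequence of sparse flat frames has a profile with $\nu(\mathbb B_{3/2})\le c_*$, then eventually every point of $\overline B$ is the centre of a child.*

*Proof.* Take $h$ from Lemma 5.1(c) with $\varepsilon=\theta^{Q+3}$. It suffices to treat a convergent sequence of points $z\in\overline{\mathbb B}_1$.

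Let $\alpha$ be as in (5.2), and let $\pi$ be the part of degree one of $P_B\circ\Psi_{z,\alpha}$. Put $B'=(\Psi_B(z),p+s\pi,\theta s)$. By (5.2), the fields at the centre involve only $\partial_{z^{(1)}}$, up to $o(1)$. Hence, by (3.3) and (4.1), the control of $B'$ is $\alpha+o(1)$ in the system $\Sigma_B$.

It follows that $\Sigma_{B'}=\hat\Sigma+o(1)$, so $B'$ is admissible. It also follows that $P_B$ becomes $G+o(1)$ plus a constant in the frame $B'$.

Express $P_B+\kappa h$ in the frame $B'$. Let $P_{B'}$ be its Taylor polynomial of degree $\le2$, lowered by $\kappa/2$. This polynomial is bounded, since $G\in\mathcal K_0$. The Taylor remainder is $O(\theta\kappa)$ in $C^2(\mathbb B_R)$.

We have $\psi\ge h-\varepsilon$. Also $\psi\le h+C\varepsilon\theta^{-Q}$ at some point of $\frac12B'$. In the units of $B'$, both errors are $O(\theta\kappa)$. This gives the two inequalities for $u_{B'}$. Finally,
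$$\mathcal T(G_{B'})=\mathcal T(G_B)-\kappa\mathcal Lh(z)+O(\theta\kappa)=\tau_*+O(\theta\kappa).\qquad∎$$

## 6. The measure estimate

### 6.1 The stopping time

We construct finite families $\mathcal F_k$ of flat frames of scale $s_k=\theta^k$. Let $\mathcal F_0=\{B_0\}$, where $B_0=(0,0,1)$ and $P_{B_0}=G_0-2\kappa^2$. By (A1) and Lemma 5.1(a), its profile is $\psi=0$, with $\nu=0$. We declare $B_0$ active. Put $A_0=3B_0$, and $A_k=\bigcup_{\mathcal F_k}B$ for $k\ge1$.

For $k\ge1$, a frame $B\in\mathcal F_k$ is:

- *rich* if $|\mathcal G\cap RB|>\eta s_k^Q$;
- *stopped* if $RB\subset A_k$, and either $B$ is rich or some point of $\overline B$ is not the centre of a child;
- *active* if $R'B\subset A_k$ and $R'B$ meets no stopped frame of $\mathcal F_k$.

To form $\mathcal F_{k+1}$, cover the closures of the active frames by their children. Choose each new centre outside the boxes already chosen.

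A child $B'$ of $B$ satisfies $R'B'\subset2B$. Since active frames are not rich, all frames in the construction are sparse.

**Lemma 6.1.** *Let $B,\tilde B\in\mathcal F_k$ and $1\le\lambda\le\theta^{-1/2}$. If $\lambda B$ meets $\lambda\tilde B$, then $\tilde B$ is a $C\lambda$-neighbour of $B$. If moreover $\lambda\le4$, then*
$$\|(\phi_B-\phi_{\tilde B})\circ\Psi_B\|_{C^4(\mathbb B_6)}\le C\kappa s_k^2 .$$

*Proof.* We argue by induction on $k$. The doubled boxes of the two parents meet. Hence, in the frame of one parent, $\phi_B$ and $\phi_{\tilde B}$ are both $o(1)$-close to the same bounded polynomial.

Since $P_B$ is bounded, $\alpha_B$ is within $Cs_k$ of the extremal control of $d\phi_B(y)$, and likewise for $\tilde B$. By (4.1),
$$\|\alpha_B-\alpha_{\tilde B}\|_\infty\le C\big(s_k+|y^{(1)}-\tilde y^{(1)}|\big)\le C\lambda s_k .$$
Again by (4.1), in the parent frame the control of $(y,p)$ is, up to $o(1)$, an affine function of $(y^{(1)},p)$ which is injective in $p$. Thus $|p-\tilde p|\le C\lambda s_k$. Applying (F2) at a common point of the two boxes proves the first assertion.

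If $\lambda\le4$, the sets $5B$ and $5\tilde B$ share a ball of definite size. The function $(\phi_B-\phi_{\tilde B})/(\kappa s_k^2)$ is within $o(1)$ of a polynomial of degree $\le2$. If these polynomials were unbounded, one of the two profiles would be infinite on a ball, contrary to Lemma 5.1(a). So they are bounded. Their limit is the difference of two profiles, and Lemma 5.1(a) gives the uniform constant. ∎

Consequently, each $\mathcal F_k$ is finite, and its dilated boxes have bounded overlap. The sets $A_k$ decrease. We put $a_k=|A_k\setminus A_{k+1}|$, so that $\sum_ka_k\le C$.

If $B\in\mathcal F_k$ is stopped, then $RB$ misses $2B'$ for every $B'\in\mathcal F_{k+1}$. If $\overline B$ meets $\partial A_k$, then $B$ misses $A_{k+1}$.

Call $B\in\mathcal F_k$ *$J$-deep* if $3B\subset A_{k+J}$. If $B$ is not $J$-deep, then either it misses $A_{k+J}$, or $3B$ meets $\partial A_{k+J}$. In the second case, $4B$ contains a box of $\mathcal F_{k+J}$ that misses $A_{k+J+1}$. Therefore
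$$\sum_{B\in\mathcal F_k\text{ not }J\text{-deep}}|B|\le C_{J,\theta}(a_k+\dots+a_{k+J}).\tag{6.1}$$

**Lemma 6.2.** *Every point of $\bigcap_kA_k$ is good. Moreover,*
$$\Big|\tfrac12B_0\setminus\bigcap_kA_k\Big|\le C\sum_{\text{stopped}}|B|,\qquad\sum_{\text{stopped, rich}}|B|\le C\kappa .$$

*Proof.* Let $x\in B_k\in\mathcal F_k$ for all $k$. Then $p_k\to p$ with $|p_k-p|\le Cs_k$. By (F2), the singular terms of $(x,p,s_k)$ are bounded for all $k$, so they vanish.

On $2B_k$, the function $\phi_{B_k}-p\cdot x^{(1)}$ is within $Cs_k^2$ of a constant $c_k$, and $|c_k-c_{k+1}|\le Cs_k^2$. Flatness and lower semicontinuity identify $\lim c_k$ with the value of $u-p\cdot x^{(1)}$ at $x$. The lower bounds then give (3.4).

Next let $x\in\frac12B_0\cap(A_k\setminus A_{k+1})$. Then $x$ lies in an inactive frame $B\in\mathcal F_k$. Either $R'B$ meets a stopped frame, or it meets an inactive $\tilde B\in\mathcal F_{k-1}$, in which case $2R'B\subset2\tilde B$. Iterate this alternative. At $k=1$ only the first case can occur, because $R'B\subset B_0\subset A_1$. Hence $x\in CR'B_*$ for some stopped $B_*$.

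Finally, the sets $RB$ with $B$ stopped lie in $A_k\setminus A_{k+1}$, so they have bounded overlap across all generations. The last estimate follows from $|\mathcal G\cap\mathbb B_j|\le\kappa\eta$. ∎

It remains to bound the stopped frames which are not rich.

### 6.2 The approximate mass

For $x\in A_k$, take the first $B\in\mathcal F_k$ containing $x$ (take $B_0$ if $k=0$). Set
$$w_k(x)=\phi_B(x)+\inf(u-\phi_B),$$
where the infimum is over the Euclidean ball of radius $\rho$ about $x$ in the chart of $B$.

By Lemma 5.1(a), applied to profiles, this infimum lies between $0$ and $C_\rho\kappa s_k^2$. Lemma 6.1 gives $|w_{k+1}-w_k|\le C_\rho\kappa s_k^2$. Let $w(x)$ be the last of the values $w_k(x)$, or their limit. For $B\in\mathcal F_k$,
$$|w-\phi_B|\le C_\rho\kappa s_k^2\quad\text{on }3B.\tag{6.2}$$

Along a sequence of these frames with profile $\psi$, we have, in the chart of $B$,
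$$\limsup\Big\|\frac{w-\phi_B}{\kappa s_k^2}-\psi\Big\|_{L^1(\mathbb B_3)}\le\omega_\theta(\rho),\tag{6.3}$$
where $\omega_\theta$ is a modulus depending on $\theta$.

To see this, fix $I$. Up to $C_\rho\theta^{2I}\kappa s_k^2$, we may replace $w(x)$ by some $w_i(x)$ with $k-1\le i\le k+I$. By Lemma 6.1, $(w_i-\phi_B)(x)$ is, up to $C_\theta\rho\kappa s_k^2$, an infimum of $u-\phi_B$ over a neighbourhood of $x$. This neighbourhood contains a ball whose radius is independent of $j$, and it has diameter at most $C_\theta\rho$.

Letting first $j$ and then $I$ tend to infinity, the normalized function lies asymptotically between $\psi^{C_\theta\rho}-C_\theta\rho$ and $\psi+C_\theta\rho$. Now (6.2) and Lemma 5.1(b) give (6.3).

Let $\tilde\phi_B$ be the best $L^2(\mathbb B_3)$ approximation of $w$ by functions of the form $p\cdot x^{(1)}+s_k^2P\circ\Psi_B^{-1}$. Define
$$\beta_B=s_k^{-2}\|(w-\tilde\phi_B)\circ\Psi_B\|_{L^2(\mathbb B_3)}+\kappa^2s_k\le C_\rho\kappa .$$
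The errors in (F1) and (F2) are $o(\beta_B)$.

For $\chi$ supported in $3B$, let $\|\chi\|_B$ be its $C^3$ norm in the chart of $B$. Define, in the sense of distributions,
$$\mu_B(\chi)=\int\chi\,\Big(\mathcal T[\tilde\phi_B]-\tau_*+\mathcal T'[\tilde\phi_B](w-\tilde\phi_B)\Big)dx .$$

Suppose $2B$ meets $2B'$, and their generations differ by at most $J$. Both functions approximate $w$ on a common ball, so $\tilde\phi_B-\tilde\phi_{B'}$ is $O_{J,\theta}(\beta_B+\beta_{B'})$ in the normalized $C^4$ norm. Taylor's formula for $\mathcal T$ and an integration by parts give, for $\chi$ supported in both tripled boxes,
$$|\mu_B(\chi)-\mu_{B'}(\chi)|\le C_{J,\theta}(\beta_B+\beta_{B'})^2\|\chi\|_B|B|.\tag{6.4}$$

Choose functions $\chi_B\ge0$ supported in $2B$, with $\|\chi_B\|_B\le C$ and $\chi_B\ge1/C$ on $\frac32B$, such that $\zeta_k=\sum_{\mathcal F_k}\chi_B$ is at most $1$ and equals $1$ on $A_k$. Put
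$$\bar\mu_B=\mu_B(\chi_B)\Big/\int\chi_B,\qquad\bar\mu_k=\sum_{B\in\mathcal F_k}\bar\mu_B\chi_B .$$
By Lemma 4.3(b), $\mathcal T[\tilde\phi_B]$ is constant up to $o(\beta_B)$. Hence
$$\Big|\mu_B(\chi)-\bar\mu_B\int\chi\Big|\le C\beta_B\|\chi\|_B|B|,\qquad|\bar\mu_B|\le C_\rho\kappa.\tag{6.5}$$
Also $|\bar\mu_B-\bar\mu_{\tilde B}|\le C(\beta_B+\beta_{\tilde B})$ for frames of the same generation whose doubled boxes meet.

### 6.3 The Carleson estimate

**Lemma 6.3.** *The quantities $\mathcal D_k=\sum_{B\in\mathcal F_k}\beta_B^2|B|$ satisfy $\sum_k\mathcal D_k\le C_\rho\kappa^2$.*

*Proof.* Let $k\ge1$ and $B\in\mathcal F_k$. Let $\mathcal D_i(B)$ be the sum of $\beta_{B'}^2|B'|$ over the $B'\in\mathcal F_{k+i}$ for which $2B'$ meets $2B$. Put
$$e_B=\sup\Big\{|B|^{-1}\Big|\mu_B(\chi)-\bar\mu_B\int\chi\Big|:\ \|\chi\|_B\le1,\ \operatorname{supp}\chi\subset\tfrac32B\Big\}.$$

*Step 1.* Given $\varepsilon>0$, there are $I$ and $C_{\varepsilon,\theta}$ such that every $I$-deep $B$ satisfies
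$$\sum_{B'\text{ child of }B}\beta_{B'}^2|B'|\le\tfrac18\beta_B^2|B|+\varepsilon\mathcal D_I(B)+C_{\varepsilon,\theta}\,e_B^2|B|.\tag{6.6}$$

Fix $I$ and suppose that no constant works. The left side is at most $C_\theta\beta_B^2|B|$, so there is a sequence of counterexamples with $e_B=o(\beta_B)$.

In the chart of $B$, the functions $h_j=(w-\tilde\phi_B)/(\beta_Bs_k^2)$ converge weakly in $L^2$, along a subsequence, to some $h$ of norm at most $1$. Since $e_B=o(\beta_B)$, the function $\mathcal Lh$ is constant in $\mathbb B_{3/2}$. Hypoellipticity gives $\|h\|_{C^3(\mathbb B_{5/4})}\le C$.

On each relevant $B'\in\mathcal F_{k+I}$, the function $h_j$ is within $C\theta^{2I}\beta_{B'}/\beta_B$, in mean square, of a function bounded in $C^1$. These boxes cover $\frac32B$. Therefore
$$\|h_j-h\|_{L^2(\mathbb B_{3/2})}^2\le C\theta^{4I}\frac{\mathcal D_I(B)}{\beta_B^2|B|}+o(1).$$
Approximate $h$ on each child by its Taylor polynomial of degree $\le2$. The left side of (6.6) is then at most
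$$(C\theta^2+o(1))\beta_B^2|B|+C\theta^{4I-4}\mathcal D_I(B).$$
This is a contradiction when $C\theta^2<\frac18$ and $C\theta^{4I-4}<\varepsilon$.

*Step 2.* Let $J\ge I$ and $l=k+J$. Suppose that $B$ is $J$-deep and $\chi$ is supported in $2B$. By (6.4),
$$\mu_B(\chi)=\sum_{B'\in\mathcal F_l}\mu_{B'}(\chi_{B'}\chi)+O_{J,\theta}\big(\beta_B^2\|\chi\|_B|B|\big).\tag{6.7}$$
By the definition of $\bar\mu_{B'}$ and (6.5),
$$\Big|\mu_{B'}(\chi_{B'}\chi)-\bar\mu_{B'}\int\chi_{B'}\chi\Big|\le C\beta_{B'}|B'|\,\|\chi-\chi(y')\|_{B'},\tag{6.8}$$
where $y'$ is the centre of $B'$ and the norm is taken on $2B'$.

This last norm is at most $C\theta^J\|\chi\|_B$, with $C$ independent of $J$. Indeed $|p'-p|\le Cs_k$, so (F2) applies at scale $s_k$. Consequently
$$e_B^2|B|\le C\int\chi_B(\bar\mu_l-\bar\mu_B)^2+C\theta^{2J}\mathcal D_J(B)+o(1)\beta_B^2|B|.\tag{6.9}$$

*Step 3.* Put $\mathcal E_k=\sum_{\mathcal F_k}\bar\mu_B^2\int\chi_B$. Expanding the square and using Jensen's inequality,
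$$\sum_{B\in\mathcal F_k}\int\chi_B(\bar\mu_l-\bar\mu_B)^2\le\mathcal E_l-\mathcal E_k+2\Big(\sum_{B\in\mathcal F_k}\bar\mu_B\,\mu_B(\chi_B)-\int\bar\mu_k\bar\mu_l\Big).$$

By (6.7), (6.5) and (6.1), the sum in parentheses equals $\sum_{\mathcal F_l}\mu_{B'}(\chi_{B'}\bar\mu_k)$ up to
$$o(1)\mathcal D_k+C_{\rho,J}\kappa^2(a_k+\dots+a_l).$$
On $A_k$, the derivatives of $\bar\mu_k$ in the chart of a frame of $\mathcal F_k$ are bounded by $C$ times the sum of the neighbouring $\beta_B$. So (6.8), applied to $\chi=\bar\mu_k$, bounds the remaining difference by $C\theta^J(\mathcal D_k+\mathcal D_l)$.

Now sum (6.6) and (6.9) over the $J$-deep frames, and use (6.1) for the others. Choose first $\varepsilon$ small and then $J$ large. We obtain
$$\mathcal D_{k+1}\le\tfrac14\mathcal D_k+\tfrac18\mathcal D_{k+I}+\tfrac18\mathcal D_{k+J}+C_\theta(\mathcal E_{k+J}-\mathcal E_k)+C_\rho\kappa^2(a_k+\dots+a_{k+J}).$$
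Each $\mathcal D_k$ and each $\mathcal E_k$ is at most $C_\rho\kappa^2$. Summing over $1\le k\le K$ and absorbing the first three terms proves the lemma. ∎

### 6.4 Proof of Proposition 4.1

Put $M_k=\sum_{\mathcal F_k}\mu_B(\chi_B)$. Since $\zeta_k=1$ on the support of $\zeta_{k+1}$, estimate (6.4) gives
$$M_k-M_{k+1}=\sum_{B\in\mathcal F_k}\mu_B\big(\chi_B(1-\zeta_{k+1})\big)+O_\theta(\mathcal D_k+\mathcal D_{k+1}).$$
By Lemma 6.3, for every $K$,
$$\sum_{1\le k<K}\ \sum_{B\in\mathcal F_k}\mu_B\big(\chi_B(1-\zeta_{k+1})\big)=M_1-M_K+O_\rho(\kappa^2).\tag{6.10}$$

Replacing $\tilde\phi_B$ by $\phi_B$ in the definition of $\mu_B$ produces an error $O_\rho(\kappa^2)\|\chi\|_B|B|$. Hence, by (6.3), along a sequence of frames with a profile,
$$\Big|\frac{\mu_B(\chi)}{\kappa s_k^Q}-\nu(\chi\circ\Psi_B)\Big|\le\big(C\omega_\theta(\rho)+o(1)\big)\|\chi\|_B .$$
Write $\omega'=\omega_\theta(\rho)+o(1)$. This has the following consequences.

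- Since $\nu\ge0$, each term on the left of (6.10) is at least $-C_\theta\omega'\kappa|B|$. It vanishes if $B$ is 1-deep. By (6.1), these errors add up to at most $C_\theta\omega'\kappa$.
- For the same reason, $M_K\ge-C\omega'\kappa$.
- The profile of $B_0$ has $\nu=0$. So (6.4) gives $M_1\le C_\theta\omega'\kappa$.
- If $B$ is stopped and not rich, then $\zeta_{k+1}=0$ on $2B$. By Lemma 5.3, its term is at least $(c_*/C-C\omega')\kappa|B|$.

Therefore
$$\sum_{\text{stopped, not rich}}|B|\le C_\theta\,\omega'/c_* .$$
The families $\mathcal F_k$ and the constant $c_*$ do not depend on $\rho$. Choose $\rho$ small and then $j$ large. By Lemma 6.2, at least half of $\frac12B_0$ consists of good points. This contradicts (A1). ∎

## 7. Proof of the main results

*Proof of Theorem 2.1.* Let $\mathcal G$ be the good set of $u(\cdot,0)$. By Lemma 3.2 and Proposition 3.1, it suffices to show that
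$$E=\{u(\cdot,0)<\infty\}\setminus\mathcal G$$
is null.

Give $\operatorname{ad}_{X_0}^kX_i$ the weight $2k+1$, and add weights under brackets. By (H1) and analyticity, outside a closed null set the resulting flag has locally constant ranks and spans $TM$.

At such a point, the coordinates of the second kind of an adapted basis are privileged. This means that a bracket of weight $e$ has only terms of degree $\ge-e$ [12]. The boxes in these coordinates are comparable to the balls of a locally doubling metric [24]. If $|E|>0$, we can therefore choose $x_0\in E$ which is a density point of $E$ for these boxes.

In these coordinates, with their dilations $\delta_r$, consider the system $\Sigma^0=(Y,b)$ obtained by shifting with the zero control. Its fields are
$$Y_i(t)=\sum_k\frac{t^k}{k!}\operatorname{ad}_{X_0}^kX_i .$$
For small rational $r$, put
$$Y_{r,i}(t)=r\,\delta_r^*Y_i(r^2t),\qquad b_r(t,z)=r\,b(r^2t,\delta_rz),\qquad u_r=u(\delta_r\,\cdot,0).$$
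This is the original problem on $[0,r^2]$, reparametrized in time. It satisfies (S) by Lemma 3.1, and its good points correspond to points of $\mathcal G$.

These systems depend analytically on $r$. As $r\to0$, they converge to a bracket-generating system with $b=0$. By the choice of $x_0$, they form a bad sequence.

By lower semicontinuity, the constant $u(x_0,0)$ touches $\underline u$ from below at $0$. Its extremal control is zero, so this contact has finite type. This contradicts Proposition 4.1. ∎

*Proof of Corollary 2.1.* Apply Theorem 2.1 with $g=g[m(T)]$. Since $m_0$ is absolutely continuous, $\mathbf P$-almost every arc starts in $\mathcal G$, and hence equals $\gamma_x$ for its starting point $x$. Part 2 of the theorem gives the absolute continuity of $m(t)$. ∎

*Proof of Corollary 2.2.* Let $y$ be the target. Let $\exp$ send a final covector in $T_y^*M$ to the initial point of its extremal.

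By Theorem 2.1 and Sard's theorem, almost every point $x$ of the domain has a unique optimal control, and this control comes from a regular point of $\exp$. In particular it is not singular. The nearby extremals give an analytic upper bound for $u(\cdot,0)$ near $x$, with equality at $x$.

If $x_j\to x$, optimal controls from $x_j$ converge weakly to the optimal control from $x$. Their costs converge, so the convergence is strong. They are therefore nonsingular for large $j$, hence normal, and their covectors converge. So they belong to the same family of extremals, and the upper bound equals $u(\cdot,0)$ near $x$. ∎

*Proof of Theorem 2.2.* 1. By Kantorovich duality, there is a continuous function $g$ on $\operatorname{supp}m_1$ such that every optimal plan is concentrated on pairs $(x,y)$ where $y$ minimizes $g+\frac12d^2(x,\cdot)$. Extend $g$ by $+\infty$.

Every Wasserstein geodesic is the family of marginals of a measure on minimizing geodesics whose endpoints form an optimal plan [30, Chapters 5 and 7]. These curves are optimal for (1.2) with $F=0$ and $T=1$. Theorem 2.1 gives both assertions.

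2. Let $\varphi$ be a bounded 1-Lipschitz Kantorovich potential. The optimal plans are those concentrated on
$$S=\{(x,y):\varphi(x)-\varphi(y)=d(x,y)\}.$$
A *ray* is a unit-speed geodesic along which $\varphi$ decreases at unit rate. A ray of length $T$ is optimal for $g=\varphi$ and $F=0$, because
$$\varphi(y)+\frac{d^2(x,y)}{2T}\ge\varphi(x)-\frac T2 .$$
Apply Theorem 2.1 for every rational $T$. For $x$ in a set $\mathcal G'$ of full measure, all rays from $x$ are restrictions of a single curve $\gamma_x$, which is analytic before its final point.

Among the optimal plans, choose $\pi$ minimizing $\int d^2\,d\pi$. By cyclical monotonicity [4], $\pi$ is concentrated on a $\sigma$-compact set $\Gamma\subset S$ with the following property: exchanging the targets of two pairs of $\Gamma$ cannot decrease the sum of the squared distances, provided the new pairs lie in $S$.

Suppose $\pi$ is not induced by a map. Then there are a number $c$, a rational $T>0$ and a compact set $E\subset\mathcal G'\cap\{\varphi\ge c+T\}$ of positive measure, such that every $x\in E$ has two targets $y_1,y_2$ in $\Gamma$ with
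$$\varphi(y_1)>c>\varphi(y_2).$$

By Theorem 2.1, each of the sets $\{\gamma_x(t):x\in E\}$, $0<t<T$, has positive measure. There are uncountably many of them, so two must meet. Thus $\gamma_x(t)=\gamma_{\tilde x}(\tilde t)$ for some $x,\tilde x\in E$ and $t>\tilde t$.

By uniqueness, the two rays coincide from that point on. By analyticity, $\tilde x=\gamma_x(t-\tilde t)$. Hence $x,\tilde x,\tilde y_1,y_2$ lie in this order on one ray, with $x\ne\tilde x$ and $\tilde y_1\ne y_2$.

Exchanging the targets of $(x,y_2)$ and $(\tilde x,\tilde y_1)$ keeps both pairs in $S$ and strictly decreases the sum of the squared distances. This is a contradiction. ∎

## References

1. Y. Achdou, P. Mannucci, C. Marchi, N. Tchou, Deterministic mean field games with control on the acceleration, NoDEA 27 (2020).
2. A. Agrachev, Any sub-Riemannian metric has points of smoothness, Dokl. Math. 79 (2009).
3. A. Agrachev, P. Lee, Optimal transportation under nonholonomic constraints, Trans. Amer. Math. Soc. 361 (2009).
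4. L. Ambrosio, A. Pratelli, Existence and stability results in the $L^1$ theory of optimal transportation, Lecture Notes in Math. 1813, Springer, 2003.
5. L. Ambrosio, S. Rigot, Optimal mass transportation in the Heisenberg group, J. Funct. Anal. 208 (2004).
6. D. Barilari, F. Boarotto, On the set of points of smoothness for the value function of affine optimal control problems, SIAM J. Control Optim. 56 (2018).
7. S. Bianchini, F. Cavalletti, The Monge problem for distance cost in geodesic spaces, Comm. Math. Phys. 318 (2013).
8. J.-M. Bony, Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés, Ann. Inst. Fourier 19 (1969).
9. S. Borza, L. Rizzi, Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures, preprint, 2025.
10. P. Cannarsa, R. Capuani, Existence and uniqueness for mean field games with state constraints, Springer INdAM Ser. 28, 2018.
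11. P. Cannarsa, C. Sinestrari, *Semiconcave Functions, Hamilton–Jacobi Equations, and Optimal Control*, Birkhäuser, 2004.
12. W. Choi, R. Ponge, Privileged coordinates and nilpotent approximation of Carnot manifolds, I, J. Dyn. Control Syst. 25 (2019).
13. G. David, S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, Amer. Math. Soc., 1993.
14. L. De Pascale, S. Rigot, Monge's transport problem in the Heisenberg group, Adv. Calc. Var. 4 (2011).
15. A. Figalli, N. Juillet, Absolute continuity of Wasserstein geodesics in the Heisenberg group, J. Funct. Anal. 255 (2008).
16. A. Figalli, L. Rifford, Mass transportation on sub-Riemannian manifolds, Geom. Funct. Anal. 20 (2010).
17. J.-P. Françoise, Y. Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, J. Funct. Anal. 146 (1997).
18. L. Hörmander, Hypoelliptic second order differential equations, Acta Math. 119 (1967).
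19. F. Jean, *Control of Nonholonomic Systems: from Sub-Riemannian Geometry to Motion Planning*, Springer, 2014.
20. E. Le Donne, A. Lerario, L. Nalon, N. Paddeu, L. Rizzi, Sard property for rank 2 polarizations in metabelian Lie groups, arXiv:2607.12530.
21. A. Lerario, L. Rizzi, D. Tiberio, A sub-Riemannian endpoint map with no regular values, arXiv:2609.05991.
22. P. Mannucci, C. Marchi, N. Tchou, Non coercive unbounded first order Mean Field Games: the Heisenberg example, arXiv:2112.15332.
23. T. Nagano, Linear differential systems with singularities and an application to transitive Lie algebras, J. Math. Soc. Japan 18 (1966).
24. A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I, Acta Math. 155 (1985).
25. D. Preiss, Differentiability of Lipschitz functions on Banach spaces, J. Funct. Anal. 91 (1990).
26. L. Rifford, Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry, J. Éc. polytech. Math. 10 (2023).
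27. L. Rifford, E. Trélat, Morse–Sard type results in sub-Riemannian geometry, Math. Ann. 332 (2005).
28. T. Rossi, A. J. A. Schiavoni Piazza, A. Socionovo, Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds, arXiv:2603.23068.
29. O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).
30. C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
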